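\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dH}{\mathsf{H}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Absolute continuity for arbitrary translations]{Absolute continuity of self-similar measures with algebraic contractions and arbitrary translations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a self-similar measure on $\R$ is absolutely continuous when its random walk entropy exceeds its Lyapunov exponent, provided that the contraction ratios are algebraic and not of Pisot--Salem type. The translations are arbitrary real numbers and no separation is assumed. For equal algebraic ratios the arithmetic condition is optimal. The main step is a large deviation estimate for the Fourier transform.
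\end{abstract}
\maketitle

\section{Introduction}
Finitely many affine contractions $S_i$ of $\R$, chosen with probabilities $p_i>0$, have a unique stationary measure
\[
\mu=\sum_i p_i\cdot\mu\circ S_i^{-1},
\]
their \emph{self-similar measure}. Tsujii \cite{T} proved that, unless $\mu$ is a point mass, its Fourier transform $\F\mu(\xi)=\int e^{-2\pi i\xi x}d\mu(x)$ decays like a power of $|\xi|$ outside a sparse set of frequencies. He asked for a finer description of its large values. These exceptional frequencies are the obstacle to using such an estimate for the classical question whether $\mu$ has a density (see \cite{PSS} for its history). Here we control them well enough to answer that question for a wide class of systems.

A simple setting shows the problem. Let $1/3<\lambda<1/2$ and
\[
S_1(x)=\lambda x,\quad S_2(x)=\lambda x+1,\quad S_3(x)=\lambda x+t,\quad p_1=p_2=p_3=1/3 .
\]
The measures $\mu_t$ are the projections of a planar Sierpi\'nski measure of dimension greater than one. By Marstrand's theorem almost all of them are absolutely continuous, and one would like to know which. Write $h$ for the random walk entropy and $\chi$ for the Lyapunov exponent, both defined in the next section. In the example $\chi=\log(1/\lambda)$, and $h=\log 3$ for all but countably many $t$. The following is known.
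\begin{itemize}
\item[(A)] The dimension of $\mu$ is $\min\{1,h/\chi\}$. After the work of Hochman \cite{H} on algebraic parameters and of Rapaport \cite{R} on algebraic ratios with arbitrary translations, this was recently proved in general in \cite{O} and \cite{KK2}.
\item[(B)] For typical parameters, $h>\chi$ implies absolute continuity \cite{Sh,SS,SSS}. In the example the exceptional $t$ form a set of dimension zero, but the proof does not identify it. Explicit absolutely continuous measures were found by Garsia \cite{Ga}, Varj\'u \cite{V}, Kittle \cite{Ki} and Kittle and Kogler \cite{KK1}. These results need exponential separation, together with either a very special ratio or a large value of $h/\chi$. The sufficiency of $h>\chi$ is recorded as a folklore conjecture in \cite{KK1}.
\item[(C)] Some further hypothesis is necessary. Simon and V\'ag\'o \cite{SV} showed that the natural measure on the Sierpi\'nski carpet, whose ratio is $1/3$, has singular projections in a dense $G_\delta$ set of directions.
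\end{itemize}
There are recent theorems on all projections of fractals with rotations or non-linearity, such as \cite{ARW,JS}. They do not apply to the example.

We show that, for algebraic $\lambda$, the phenomenon (C) occurs precisely when $1/\lambda$ is a Pisot or Salem number. For instance, if $\lambda=2/5$ then $\mu_t$ is absolutely continuous for \emph{every} irrational $t$.

To describe the mechanism, let $\|x\|$ be the distance from $x$ to $\Z$. The product formula gives $|\F\mu_t(\xi)|\le\exp(-c\sum_{j\ge 0}\|\xi\lambda^j\|^2)$, so the large deviations of $\F\mu_t$ are controlled by
\begin{equation}\label{eq:intro}
\frac1n\log\int_{|\xi|\le\lambda^{-(1+\eta)n}}\exp\Big(-\beta\sum_{j<n}\|\xi\lambda^j\|^2\Big)\,d\xi .
\end{equation}
For $\eta=0$, the Erd\H{o}s--Kahane argument (compare \cite{MS}) bounds this by $e^{-c\beta}+o(1)$ when $\beta$ is large. If $1/\lambda$ is algebraic and neither Pisot nor Salem, we obtain the bound $e^{-c\beta^{3/2}}+o(1)$ for some $\eta>0$, along a geometric sequence of $n$. Both improvements matter. Because $\eta>0$, a partial sum of the random series defining $\mu$ is nearly uniform at a scale far below the size of its last term. Because the bound is superexponential in $\beta$, iterating this fact makes the oscillation of $\mu$ at scale $r$ decay faster than every power of $\log(1/r)$.

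\section{Result}
Let $\mathcal A$ be a finite set. For $i\in\mathcal A$, let $S_i(x)=a_ix+b_i$ with $0<|a_i|<1$ and $b_i\in\R$, and let $p_i>0$ with $\sum p_i=1$. Let $\mu$ be the self-similar measure. We put
\[
\chi=-\sum_ip_i\log|a_i|,\qquad h=\lim_{n\to\infty}\frac1nH(S_{i_1}\circ\dots\circ S_{i_n}),
\]
where the letters are independent with law $(p_i)$ and $H$ is Shannon entropy. The limit is also the infimum. If distinct words give distinct maps, then $h=-\sum p_i\log p_i$. If $h<\chi$, then $\mu$ is singular.

We assume throughout that the ratios $a_i$ are algebraic. Let $K\subset\R$ be the field they generate, and let $\infty$ be the place of $K$ given by this inclusion. Consider the condition
\begin{itemize}
\item[(N)] there is a place $v\ne\infty$ of $K$ such that $\sum_ip_i\log|a_i|_v<0$.
\end{itemize}
If all $a_i$ equal $\lambda\in(0,1)$, then (N) says that $1/\lambda$ is neither a Pisot number (integers included) nor a Salem number. For rational ratios it holds, for example, when the numerators have a common prime factor.

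\begin{Theorem}\label{th:main}
Suppose that {\rm(N)} holds. Then $\mu$ is absolutely continuous for every choice of real translations $b_i$ such that $h>\chi$. Its density $f$ satisfies
\[
\|f(\cdot+r)-f\|_{L^1}=O\big((\log 1/r)^{-A}\big)\quad\text{as $r\to+0$, for every $A>0$.}
\]
If {\rm(N)} fails, the same is true provided that the $b_i$ are algebraic.
\end{Theorem}

For equal ratios, (N) is exactly the right condition.

\begin{Corollary}\label{cor:iff}
For algebraic $\lambda\in(0,1)$, the following are equivalent.
\begin{itemize}
\item[(a)] Every self-similar measure with all ratios equal to $\lambda$ and with $h>\chi$ is absolutely continuous.
\item[(b)] $1/\lambda$ is neither a Pisot number nor a Salem number.
\end{itemize}
\end{Corollary}

We also obtain a form of Marstrand's theorem with a countable and explicit set of possible exceptions.

\begin{Corollary}\label{cor:proj}
Let $Q\subset\R^2$ be the attractor of homotheties $z\mapsto a_iz+z_i$ satisfying the open set condition, with $s=\dim Q>1$. Suppose that {\rm(N)} holds for $p_i=|a_i|^s$. Then $Q$ projects to a set of positive length, and its natural measure to an absolutely continuous measure, in every direction in which distinct words project to distinct maps. Only countably many directions fail this condition.
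\end{Corollary}

\begin{Remark}
We do not treat transcendental ratios or the critical case $h=\chi$. The implied constants in Theorem \ref{th:main} are ineffective, because the proof uses the Subspace Theorem.
\end{Remark}

\section{Proof}

\subsection{Preliminaries}
We write $\dH$ for differential entropy and $I$ for mutual information. Let $G$ be a standard Gaussian variable independent of everything else, and let $g_r$ be the density of $rG$. For a bounded random variable $W$, a $\sigma$-algebra $\cG$ and $0<r\le R$, set
\[
\Delta(W;r,R\mid\cG)=\dH(W+RG\mid\cG)-\dH(W+rG\mid\cG).
\]
This equals $I(G';W+rG+G'\mid\cG)$, where $G'$ is an independent Gaussian of variance $R^2-r^2$. Hence it increases with $\cG$ and lies in $[0,\log(R/r)]$. For a compactly supported probability measure $\rho$, de Bruijn's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:debruijn}
\int_r^R\|s(\rho*g_s)'\|_1^2\,\frac{ds}{s}\le\dH(\rho*g_R)-\dH(\rho*g_r).
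\end{equation}

Absolute values on number fields are normalized to satisfy the product formula. We use the Subspace Theorem through the following result of Evertse \cite{Ev}; see also \cite[Proposition 6.2.1]{EG}.

\begin{Theorem}[Evertse]\label{th:ev}
Let $\Sigma$ be a finite set of places of a number field, containing the infinite ones. Let $v\in\Sigma$, $n\ge1$ and $\delta>0$. There is $c>0$ such that all $\Sigma$-integers $x_1,\dots,x_n$ with no vanishing non-empty subsum satisfy
\[
|x_1+\dots+x_n|_v\prod_{i=1}^n\prod_{w\in\Sigma}|x_i|_w\ \ge\ c\,\max_i|x_i|_v\cdot\Big(\prod_{w\in\Sigma}\max_i|x_i|_w\Big)^{-\delta}.
\]
\end{Theorem}

Assume the hypotheses of Theorem \ref{th:main}. Since $h>0$, two of the maps, say $S_1$ and $S_2$, have different fixed points. After an affine change of coordinate, which is algebraic if the $b_i$ are, we have $b_1=0$ and $(a_1-1)b_2=1$. Note that
\begin{equation}\label{eq:comm}
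S_1\circ S_i-S_i\circ S_1=(a_1-1)b_i .
\end{equation}

\begin{Lemma}\label{lm:cases}
If {\rm(N)} fails, then some $b_i$ is not in $K$.
\end{Lemma}
\begin{proof}
The numbers $e_w=\sum_ip_i\log|a_i|_w$ with $w\neq\infty$ are non-negative, and their sum is $\chi$. Suppose that all $b_i$ lie in $K$. Choose $\Sigma$ so that the $a_i$ are $\Sigma$-units and the $b_i$ are $\Sigma$-integers, and let $\delta>0$. The translation part of a random composition of $n$ maps is a $\Sigma$-integer and is bounded at $\infty$. With probability tending to one, it is at most $e^{(e_w+\delta)n}$ at every other $w\in\Sigma$. There are $O(e^{(\chi+|\Sigma|\delta)n})$ such $\Sigma$-integers, and the linear part takes polynomially many values. Thus $h\le\chi$, a contradiction.
\end{proof}

We treat the two cases of Theorem \ref{th:main} together, with the following notation.
\begin{itemize}
\item If (N) holds, put $e=1$, $\mathbf b=1$, $K'=K$ and $\ell(y)=y$. Let $v$ be the place in (N).
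\item Otherwise, relabel so that the algebraic number $b=(a_1-1)b_3$ is not in $K$. Put $e=2$, $\mathbf b=(1,b)$, $K'=K(b)$ and $\ell(y_1,y_2)=by_1-y_2$. Let $v$ be the place given by $K'\subset\R$.
\end{itemize}
In both cases $\ell:K^e\to K'$ is $K$-linear and injective. For a place $w$ of $K'$, let $\chi_w=-\sum_ip_i\log|a_i|_w$. Then $\sum_w\chi_w=0$ and $\chi_v>0$. We set
\[
\eta=\frac{\chi_v}{16\sum_w|\chi_w|}.
\]

\subsection{Splitting off a sequence of coins}
In the spirit of \cite{Sh,SSS}, we write $\mu$ as an average of convolutions. One factor will keep almost all the entropy, and the other will supply Fourier decay.

For a word $\mathbf i=i_1\cdots i_n$, write $S_{\mathbf i}=S_{i_1}\circ\dots\circ S_{i_n}$. Let $d=e[K:\Q]$. For $\zeta\in\{0,1\}^d$, consider the word
\[
\mathbf w_\zeta=\mathbf v_1\pi_1\mathbf v_2\pi_2\cdots\mathbf v_d\pi_d .
\]
Here $\pi_l$ is the two-letter word $i_l1$ if $\zeta_l=0$ and $1i_l$ if $\zeta_l=1$. The words $\mathbf v_l$ and the letters $i_l\in\{2,e+1\}$ do not depend on $\zeta$. By \eqref{eq:comm},
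\[
S_{\mathbf w_\zeta}=S_{\mathbf w_0}+\sum_{l}\zeta_lc_l,
\]
where $c_l$ is $1$ or $b$ times the linear part of the prefix preceding $\pi_l$. The products of the $a_i$ span $K$ over $\Q$. We can therefore choose $\mathbf v_l$ and $i_l$ successively so that $c_l=\mathbf c_l\cdot\mathbf b$ for a $\Q$-basis $\mathbf c_1,\dots,\mathbf c_d$ of $K^e$.

Cut an infinite random word into \emph{blocks} of length $L$, a large multiple of the length of $\mathbf w_0$. Cut each block into slots of the length of $\mathbf w_0$. A block is \emph{marked} if one of its slots holds a word $\mathbf w_\zeta$.

For the $j$-th block, $j\ge0$, let $\alpha_j$ be its linear part. If it is marked, let $\mathbf w_{\zeta_j}$ be the word in the first such slot, and let $u_j$ be the linear part of the portion of the block before that slot. Otherwise let $u_j=0$, and let $\zeta_j$ be an independent uniform element of $\{0,1\}^d$. The block acts by
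\[
x\mapsto\alpha_jx+b'_j+u_j\sum_l\zeta_{j,l}c_l ,
\]
which defines $b'_j$. The words $\mathbf w_\zeta$ are equally likely, so $\zeta_j$ is uniform and independent of $(\alpha_j,u_j,b'_j)$. Put $A_j=\alpha_0\cdots\alpha_{j-1}$, $B_j=A_ju_j$ and
\[
X'_n=\sum_{j<n}A_jb'_j,\qquad X_n=X'_n+\sum_{j<n}\sum_l\zeta_{j,l}B_jc_l,\qquad X'=\lim_{n\to\infty}X'_n .
\]
Then $\lim X_n$ has law $\mu$. Given $\omega=(\alpha_j,u_j)_{j\ge0}$, the variables $b'_j$ and $\zeta_{j,l}$ are all independent.

We now fix $L$ so that two conditions hold. Put $\gamma=L\chi$. Each $(\alpha_j,u_j,\zeta_j)$ takes $L^{O(1)}$ values, so $H(X'_n\mid\omega)\ge(Lh-O(\log L))n$. The first condition is
\begin{equation}\label{eq:excess}
H(X'_n\mid\omega)\ge(\gamma+2)n\quad\text{for all $n$.}
\end{equation}

Call a word of length $n$ \emph{balanced} if the frequency of each letter $i$ is within $n^{-1/3}$ of $p_i$. Consider a uniformly random rearrangement of a balanced word of $2^k$ blocks. For $k\ge1$, let $q_k$ be the largest possible probability that one of its two halves is not balanced. For $k=0$, let $q_0$ be the largest possible probability that it is not marked. Hoeffding's inequality for sampling without replacement gives $q_k\le C\exp(-c(2^kL)^{1/3})$ for $k\ge1$. Also $q_0\to0$ as $L\to\infty$, since any fixed number of initial letters become independent with law $(p_i)$. The second condition is
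\begin{equation}\label{eq:q}
\sum_{k\ge0}q_k\le\eta/2 .
\end{equation}

From now on constants may depend on $L$. We fix an integer $\Lambda\ge1$ such that always $|\alpha_j|\ge e^{-\Lambda}$. The letter $m$ will denote a large power of two.

\subsection{The first factor has dimension one}
We need a version of the theorem in (A) that is conditional on $\omega$. The method of this subsection is that of \cite{O,KK2}. In particular, the next lemma is a variant of \cite[Theorem 1.3]{KK2}, and it is followed by the variance summation used there. We include the proofs.

\begin{Lemma}\label{lm:var}
Let $W$ take finitely many real values, and let $\cP_{s_0}$ be a partition of these values into sets of diameter at most $e^{-s_0}$. There are successive refinements $\cP_s$, indexed by the integers $s\ge s_0$, into sets of diameter at most $e^{-s}$, such that for any $k$ independent copies of $W$,
\[
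kH(W\mid\cP_{s_0})\le H(W_1+\dots+W_k)+Ck^2\sum_{s\ge s_0}e^{2s}\,\E\Var(W\mid\cP_s).
\]
The constant $C$ is absolute.
\end{Lemma}
\begin{proof}
Divide each atom of $\cP_s$ into a \emph{central} piece, consisting of its points within $e^{-s}/6$ of the conditional mean, and $O(1)$ other pieces of diameter at most $e^{-s-1}$. This defines $\cP_{s+1}$.

Condition on the $\cP_s$-atoms of all the copies. Let $U$ and $U'$ be $W_1$ and $W_2+\dots+W_k$, centred and multiplied by $e^s$. They are independent; let $V$ and $V'$ be their variances. The event $|U+U'|>1/12$ is determined by the sum of the copies and has probability $O(V+V')$. On this event, naming the $\cP_{s+1}$-atom of $W_1$ costs entropy $O(1)$.

Off this event the atom is central, unless $|U|>1/6$ and $|U'|>1/12$. The latter has probability $x=O(VV')$, and so it contributes entropy $O(\sqrt x)=O(V+V')$.

On averaging, the $\cP_{s+1}$-atom of $W_1$ has entropy $O(ke^{2s}\E\Var(W\mid\cP_s))$ given the sum and all the $\cP_s$-atoms. Add over the copies and over $s$, and use the chain rule.
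\end{proof}

\begin{Proposition}\label{pr:dim}
Let $\mu'_\omega$ be the law of $X'$ given $\omega$. Then, as $r\to+0$,
\[
\E\log^+\frac{\mu'_\omega([X'-r,X'+r])}{r}=o(\log 1/r).
\]
\end{Proposition}
\begin{proof}
Apply Lemma \ref{lm:var} to the law of $X'_n$ given $\omega$, with $s_0=\lceil(\gamma+1)n\rceil$ and $\cP_{s_0}$ a grid. The partitions depend only on the first $n$ terms of $\omega$. Put
\[
V(n,s)=e^{2s}\,\E\Var(X'_n\mid\omega,\cP_s)\in[0,1].
\]
By \eqref{eq:excess}, $H(X'_n\mid\omega,\cP_{s_0})\ge n-O(1)$. Given $\omega$, a sum of $k$ copies of $X'_n$ takes at most $(k+1)^{Cn}$ values. Taking $k$ large and fixed, we get $\sum_sV(n,s)\ge cn$ for large $n$. Hence some residue class modulo $\Lambda(n+1)$ contains a finite set $\mathcal S_n$ of integers $s\ge(\gamma+1)n$ with $\sum_{s\in\mathcal S_n}V(n,s)\ge c'$.

Let $J$ be large. Take $O(J)$ values of $n$, increasing very rapidly, and list the pairs $(n,s)$ with $s\in\mathcal S_n$ in decreasing order of $s$. Truncating the list, we obtain pairs $(n_i,s_i)$ with
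\[
J\le\sum_iV(n_i,s_i)\le J+1,\qquad\sum_i\mathbb P\big(|A_{n_i}|<e^{\Lambda-s_i+s_{i+1}}\big)\le\frac1J .
\]
Indeed, a term of the last sum vanishes if $n_i=n_{i+1}$. Otherwise it is as small as we wish by the law of large numbers, since $s_i\ge(\gamma+1)n_i$ and $n_i$ is much larger than $s_{i+1}$.

Let $r\le e^{-s_1}$. Define disjoint intervals $[\tau_i,\tau_i+n_i)$ successively, where $\tau_i$ is the first time $j$ after the previous interval with $|A_j|\le re^{s_i}$. By induction on $i$, outside an event of probability $1/J$ we have
\[
e^{-\Lambda}r\le|A_{\tau_i}|e^{-s_i}\le r\quad\text{for all $i$.}
\]
The $i$-th interval contributes $A_{\tau_i}W_i$ to $X'$, where $W_i$ is a copy of $X'_{n_i}$.

Let $\cG$ be generated by $\omega$, the $b'_j$ outside these intervals, and the $\cP_{s_i}$-atoms of the $W_i$. By the strong Markov property, the variables $e^{2s_i}\Var(W_i\mid\cG)\in[0,1]$ are independent with means $V(n_i,s_i)$. So their sum lies in $[J/2,2J]$ with probability $1-O(1/J)$.

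When both events occur, $X'$ given $\cG$ is a constant plus a sum of independent centred variables bounded by $r$, with total variance comparable to $Jr^2$. By the Berry--Esseen theorem, $X'+rG$ then has conditional density $O(1/(\sqrt Jr))$. Also $X'+\sqrt JrG$ has conditional variance $O(Jr^2)$. Therefore
\[
\Delta(X';r,\sqrt Jr\mid\omega)\le\Delta(X';r,\sqrt Jr\mid\cG)\le C+O(J^{-1}\log J),
\]
with constants independent of $J$. Summing over a geometric sequence of scales and letting $J\to\infty$, we get $\Delta(X';r,1\mid\omega)=o(\log1/r)$.

So $f_\omega=\mu'_\omega*g_r$ satisfies $\E\log f_\omega(X'+rG)\le o(\log 1/r)$. The negative part of this logarithm has bounded mean, because $X'+rG$ has bounded conditional second moment. Finally, $f_\omega(X'+rG)\ge ce^{-G^2}\mu'_\omega([X'-r,X'+r])/r$.
\end{proof}

\subsection{An arithmetic lemma}
A word of $2m$ blocks is divided, by repeated halving, into \emph{dyadic subwords}, down to single blocks. We call the word \emph{regular} if it and all its dyadic subwords are balanced, and all its blocks are marked.

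The next lemma says that a large frequency cannot resonate with all the coins outside a few short intervals. The use of the Subspace Theorem resembles that of Corvaja and Zannier \cite{CZ} for lacunary series.

\begin{Lemma}\label{lm:arith}
There is $\varepsilon\in(0,1/2)$ such that the following holds for any $M\ge1$, any $\sigma>0$ and all sufficiently large $m$. Take a regular word of $2m$ blocks. Let $E\subset[0,m)$ be a union of at most $M$ intervals of integers, with
\begin{equation}\label{eq:thin}
|E\cap[0,j)|\le2\eta(j+\sigma m)\quad\text{for all $j\ge0$.}
\end{equation}
If $|\xi|\le e^{(1+3\eta/2)\gamma m}$, and $\|\xi B_jc_l\|\le\varepsilon$ for all $l$ and all $j\in[0,m)\setminus E$, then $|\xi|\le e^{\gamma\sigma m}$.
\end{Lemma}
\begin{proof}
Let $\mathcal L$ be the lattice of $y\in K^e$ with $\Tr_{K/\Q}(y\cdot\mathbf c_l)\in\Z$ for all $l$. Choose a finite set $\Sigma$ of places of $K'$, containing $v$ and the infinite places, so that the $a_i$ are $\Sigma$-units and $\ell(\mathcal L)$ consists of $\Sigma$-integers. Put $\gamma_w=L\chi_w$ and $\Gamma=\sum_w|\gamma_w|=\gamma_v/(16\eta)$.

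The first $j$ blocks form a union of dyadic subwords of distinct lengths. So, for $j<2m$,
\begin{equation}\label{eq:drift}
\log|B_j|=-\gamma j+O(m^{2/3}),\qquad\log|B_j|_w=-\gamma_wj+O(m^{2/3})\quad(w\in\Sigma).
\end{equation}

Define $y_j\in K^e$ by requiring that $\Tr_{K/\Q}(B_jy_j\cdot\mathbf c_l)$ be an integer nearest to $\xi B_jc_l$ for each $l$. Then $B_jy_j\in\mathcal L$. Let $\tilde\xi\in K^e\otimes\R$ have component $\xi\mathbf b$ at $\infty$ and component $0$ at the other infinite places of $K$. Since $\Tr(B_j\tilde\xi\cdot\mathbf c_l)=\xi B_jc_l$, we have
\begin{equation}\label{eq:approx}
B_j(y_j-\tilde\xi)=O\big(\max_l\|\xi B_jc_l\|\big)\quad\text{in $K^e\otimes\R$.}
\end{equation}
It follows that
\begin{equation}\label{eq:y0}
|\ell(y_0)|_v=O(1).
\end{equation}
Indeed, for finite $v$ this is because $B_0y_0\in\mathcal L$. For infinite $v$ it follows from \eqref{eq:approx}: under (N) the component of $\tilde\xi$ at $v$ is zero, and in the other case $\ell(\xi\mathbf b)=0$.

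Put $z_j=y_j-y_{j+1}$. The ratio $B_j/B_{j+1}$ takes finitely many values. Hence $B_jz_j$ lies in a fixed lattice, and by \eqref{eq:approx} in a fixed finite set. If $\varepsilon$ is small, then $z_j=0$ whenever both $j$ and $j+1$ belong to $[0,m)\setminus E$. For $N=\lfloor(1+2\eta)m\rfloor$ we have $y_N=0$, by \eqref{eq:drift} and the bound on $\xi$. Thus
\[
y_0=\sum_{j\in E'}z_j,\qquad E'=\big(E\cup(E-1)\cup[m-1,N)\big)\cap[0,N).
\]

The set $E'$ is a disjoint union of at most $M+1$ intervals $I_i=[s_i,t_i)$. Let $x_i=\ell(\sum_{j\in I_i}z_j)$, which is a $\Sigma$-integer. By \eqref{eq:drift},
\[
\log|x_i|_w\le\gamma_wt_i+|\gamma_w||I_i|+o(m)\quad(w\in\Sigma).
\]
We have $\sum_w\gamma_w=0$, and $\sum_{w\in\Sigma}\log|x_i|_w\ge0$ if $x_i\ne0$. So, for $x_i\ne0$,
\[
\sum_{w\in\Sigma}\log|x_i|_w\le\Gamma|I_i|+o(m),\qquad\log|x_i|_v\ge\gamma_vt_i-\Gamma|I_i|-o(m).
\]

If $y_0=0$, then $\xi=O(1)$ by \eqref{eq:approx}. Otherwise take a minimal set $T$ of indices with $\sum_{i\in T}x_i=\ell(y_0)$. It has no vanishing subsum. Let $t=\max_{i\in T}t_i$. Theorem \ref{th:ev} with arbitrarily small $\delta$, together with \eqref{eq:y0} and \eqref{eq:thin}, gives
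\[
\gamma_vt\le2\Gamma\,|E'\cap[0,t)|+o(m)\le2\Gamma(4\eta t+2\eta\sigma m)+o(m)=\frac{\gamma_vt}2+\frac{\gamma_v\sigma m}4+o(m).
\]
Hence $t\le\sigma m/2+o(m)$. Since $\ell$ is injective, $y_0=\sum_{i\in T}\sum_{j\in I_i}z_j$, whose size at $\infty$ is at most $e^{\gamma t+o(m)}$. Now \eqref{eq:approx} gives the claim.
\end{proof}

\subsection{The main estimate}
The following quantity is the general form of the integral in \eqref{eq:intro}:
\[
Z_m(\beta)=\int_{|\xi|\le e^{(1+\eta)\gamma m}}\exp\Big(-\beta\sum_{j<m}\sum_l\|\xi B_jc_l\|^2\Big)\,d\xi .
\]

\begin{Proposition}\label{pr:main}
There is $c_0>0$ such that, for all sufficiently large $\beta$,
\[
\varlimsup_{m\to\infty}\frac1m\,\E\log\big(1+Z_m(\beta)\big)\le\exp(-c_0\beta^{3/2}).
\]
\end{Proposition}

Lemma \ref{lm:arith} allows exceptions on a bounded number of intervals, whereas here they may be scattered arbitrarily. We pass from one situation to the other by two inequalities for set functions. Part (a) below is modelled on a lemma of Samorodnitsky \cite{Sa}, who bounded the weight distribution of a linear code through its behaviour under erasures. Part (b) is classical. We write $E_q$ for a random subset that contains each point independently with probability $q$.

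\begin{Lemma}\label{lm:set}
Let $F$ be an increasing real function on the subsets of $\{1,\dots,n\}$.
\begin{itemize}
\item[(a)] If adding a point increases $F$ by at most $C_1$, then $\log\E e^{F(E_{q'})}\le\E F(E_q)$ for $q'=qe^{-C_1}$.
\item[(b)] If $F$ is supermodular, then $\E F(E_q)\le(1-q)F(\emptyset)+qF(\{1,\dots,n\})$.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) We use induction on $n$. Let $x$ and $x+y$ be the means of $F(E_q)$ given $n\notin E_q$ and given $n\in E_q$, so that $0\le y\le C_1$. Then
\[
\E e^{F(E_{q'})}\le(1-q')e^x+q'e^{x+y}\le e^x(1+q'e^{C_1}y)\le e^{x+qy}.
\]
(b) Adding the points of $E$ in increasing order, supermodularity gives
\[
F(E)-F(\emptyset)\le\sum_{i\in E}\big(F(\{1,\dots,i\})-F(\{1,\dots,i-1\})\big).
\]
Take expectations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:main}]
Put $R=e^{(1+\eta)\gamma m}$ and $q=\eta/2$. Let $\Xi$ be uniform on $[-mR,mR]$. Let $U_{j,l}$ be independent variables in $\R/\Z$ with density
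\[
\phi(x)=\mathrm{const}\cdot\max\{0,1-2\|x\|/\varepsilon\}^4 .
\]
For a fixed word and a set $E$ of pairs $(j,l)$ with $j<m$, define
\[
F(E)=\dH\big(\Xi\bigm|\Xi B_jc_l+U_{j,l}\bmod1,\ \ j<m,\ (j,l)\notin E\big).
\]
We call the conditioning variables the \emph{observations} of $\Xi$, and we say that those in $E$ are \emph{deleted}.

The function $F$ is increasing, and $F\le\log(2mR)=O(m)$. One observation carries information at most $C_1=-\dH(\phi)$, so the increments of $F$ are at most $C_1$. Moreover, $F(E)$ is an affine function of $|E|$ minus the joint entropy of the remaining observations. Hence $F$ is supermodular.

\smallskip
\emph{Step 1. We bound $Z_m(\beta)$ in terms of $\E F(E_q)$, for a fixed word.}
Put
\[
q'=qe^{-C_1},\qquad\delta=\big(\beta^{-1}\log(1/q')\big)^{1/2},\qquad\tau=\exp(-\delta^{-3}).
\]
Write $\phi_z=\phi(\cdot-z)$. We claim that, for large $\beta$ and $\|z\|\le\delta$,
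\begin{equation}\label{eq:KL}
\int\phi_z\log\frac{\phi_z}{(1-\tau)\phi+\tau}\le C_2\|z\|^2+2\tau,
\end{equation}
where $C_2$ does not depend on $\beta$. Let $\Omega=\{x:\|x\|\le\varepsilon/2-2\|z\|\}$. Both $\phi$ and $\phi_z$ have mass $O(\|z\|^5)$ off $\Omega$. So the integral off $\Omega$ is at most $C\|z\|^5\delta^{-3}\le C\|z\|^2$. On $\Omega$ we have $|\phi_z-\phi|\le C\|z\|\phi^{3/4}$. By $\log x\le x-1$, the integral over $\Omega$ is at most
\[
\log\frac1{1-\tau}+\int_\Omega(\phi_z-\phi)+\int_\Omega\frac{(\phi_z-\phi)^2}{\phi}\le2\tau+C\|z\|^2 .
\]
This proves \eqref{eq:KL}.

Let $\Psi(z)=e^{-C_2\|z\|^2}$ for $\|z\|\le\delta$, and $\Psi(z)=0$ otherwise. Put
\[
Z(E)=\int_{-R}^R\prod_{(j,l)\notin E}\Psi(\xi B_jc_l)\,d\xi,
\]
and let $\Theta$ be a random variable with density proportional to this integrand. Then
\[
\dH(\Theta)=\log Z(E)+C_2\sum_{(j,l)\notin E}\E\|\Theta B_jc_l\|^2 .
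\]
The mutual information between $\Theta$ and its observations is at most the mean relative entropy of their conditional law with respect to any fixed law. We take the product of the densities $(1-\tau)\phi+\tau$. By \eqref{eq:KL}, the entropy of $\Theta$ given its observations is at least $\log Z(E)-2\tau dm$.

The same lower bound holds for $\Theta+\Xi'$, where $\Xi'$ is independent and uniform on $[-(m-1)R,(m-1)R]$, as we see by conditioning on $\Xi'$. The law of $\Xi$ is a mixture of the law of $\Theta+\Xi'$, with weight $1-1/m$, and of a law with density at most $1/(2R)$. The conditional entropy for the first law is at most $O(m)$, and for the second it is at least $-C_1dm$. By concavity of conditional entropy,
\[
\log Z(E)\le F(E)+2\tau dm+O(1).
\]

For $\beta\ge C_2$, the choice of $\delta$ gives $e^{-\beta\|z\|^2}\le q'+(1-q')\Psi(z)$ for all $z$. Hence $Z_m(\beta)\le\E Z(E_{q'})$, and Lemma \ref{lm:set}(a) yields
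\begin{equation}\label{eq:step1}
\log Z_m(\beta)\le\E F(E_q)+2\tau dm+O(1).
\end{equation}
Frequencies near zero show that $Z_m(\beta)$ is bounded below independently of $m$ and the word. Also $\tau=\exp(-c\beta^{3/2})$. It remains to show that the mean of $F(E_q)$, over both $E_q$ and the word, is at most $o(m)$.

\smallskip
\emph{Step 2. We reduce to regular words.}
A random word of $2m$ blocks is balanced with probability $1-o(1)$, so we may condition on this event. Generate the word from the top down: first its letter counts, then those of its halves, and so on, and finally the arrangement inside each block. At a balanced dyadic subword of $2^k$ blocks, say that the step \emph{fails} if it produces an unbalanced half or, for $k=0$, an unmarked block. This has conditional probability at most $q_k$.

Generate a second word in the same way, conditioning each step on success. This word is regular. At each of its dyadic subwords, toss a coin with the corresponding probability of failure, and delete the subword if the coin shows failure. The first word copies each step of the second until it reaches a deleted subword. There it makes a step conditioned on failure, and it continues independently inside that subword. This gives the first word its correct law.

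If block $j$ lies in no deleted subword, then it is the same in both words. So are the letter counts of the prefix before it, and hence so is $B_j$. Given the regular word, the deletions are independent and have probabilities at most $q_k$.

Since $F$ is increasing, it suffices to bound the mean of $F$ for a fixed regular word under the following independent deletions. Each observation is deleted with probability $q$, and each dyadic subword of $2^k$ blocks is deleted with probability $q_k$.

\smallskip
\emph{Step 3. We collect the deletions into intervals.}
Fix $\sigma>0$ and a large power of two $M$. Cut $[0,m)$ into $M$ equal intervals. There are $O(M)$ dyadic subwords of more than $m/M$ blocks. The probability that one of them is deleted tends to zero, so ignoring these deletions costs $o(m)$.

Consider one of the $M$ intervals, and the dyadic subwords of one given length inside it. Condition on all other deletions. By Lemma \ref{lm:set}(b), the mean of $F$ does not decrease if these subwords are deleted all together with probability $q_k$, instead of independently. The same applies to the single observations in the interval.

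After all these replacements, each of the $M$ intervals is either kept or deleted entirely. The deletions are independent and, by \eqref{eq:q}, have probability at most $\eta$. If $M$ is large, the strong law of large numbers shows that the set of deleted blocks satisfies \eqref{eq:thin} with probability at least $1-\sigma$.

In that case, take two values of $\Xi$ compatible with the same observations. Their difference $\xi$ satisfies $|\xi|\le2mR$, and $\|\xi B_jc_l\|\le\varepsilon$ for all the blocks kept. By Lemma \ref{lm:arith}, the conditional law of $\Xi$ is carried by an interval of length $e^{\gamma\sigma m}$. So $F\le\gamma\sigma m$. The mean of $F$ is therefore at most $C\sigma m+o(m)$, and $\sigma$ is arbitrary.
\end{proof}

\subsection{Smoothness below the last term}
Fix a power $\theta$ of $1/2$ with $\theta\le\eta/4$. For a large integer $k$, put
\[
m_i=\theta^im,\qquad n_i=m_0+\dots+m_{i-1}\quad(0\le i\le k),\qquad n=n_k .
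\]
Let $\rho_\omega$ be the law of $X_n$ given $\omega$. Put $r_1=e^{-\gamma(n+2m_k/3)}$ and $r_2=e^{-\gamma(n+m_k/3)}$.

\begin{Lemma}\label{lm:smooth}
There is $C$ such that, for each large $k$ and all sufficiently large $m$, some $r\in[r_1,r_2]$ satisfies
\[
\E\|r(\rho_\omega*g_r)'\|_1\le\kappa_k:=C\theta^{-k/2}\exp(-c_0k^{3/2}/2).
\]
\end{Lemma}
\begin{proof}
Take $\sigma>0$ smaller than both $\eta\gamma\theta^k/4$ and $\exp(-c_0k^{3/2})$. Let $\nu_\omega$ be the law of $X'_n$ given $\omega$. Call $\omega$ \emph{good} if $|\log|A_j|+\gamma j|\le\sigma m$ for all $j\le n$, and $\nu_\omega$ gives mass at least $1-\sigma$ to the set of $x$ with
\[
\nu_\omega([x-e^{-\gamma n_i},x+e^{-\gamma n_i}])\le e^{-\gamma n_i+\sigma m}\quad\text{for $0\le i<k$.}
\]
Since $X'-X'_n=O(|A_n|)$, Proposition \ref{pr:dim} and Markov's inequality show that $\omega$ is good with probability $1-o(1)$.

For good $\omega$, let $\bar\nu$ be the normalized restriction of $\nu_\omega$ to this set. Let $\bar\rho$ be the convolution of $\bar\nu$ with the conditional law of $X_n-X'_n$. Then $\bar\rho$ is within $2\sigma$ of $\rho_\omega$ in total variation norm.

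For every $\xi_0\in\R$ and $i<k$, we have
\begin{equation}\label{eq:local}
\int_{|\xi-\xi_0|\le e^{\gamma n_i}}|\F\bar\nu(\xi)|^2d\xi\le Ce^{\sigma m}.
\end{equation}
To see this, convolve $e^{-2\pi i\xi_0x}d\bar\nu(x)$ with a non-negative bump of integral one and width $ce^{-\gamma n_i}$. The result has $L^1$ norm at most $1$ and supremum $O(e^{\sigma m})$. Plancherel's theorem then gives \eqref{eq:local}.

Put $\cE_i(\xi)=\sum_{n_i\le j<n_{i+1}}\sum_l\|\xi B_jc_l\|^2$. From $\cos^2\pi x\le e^{-\|x\|^2}$ and $\sum_i\cE_i\ge k\min_i\cE_i$, we get
\[
|\F\bar\rho(\xi)|^2\le\sum_{i<k}|\F\bar\nu(\xi)|^2e^{-k\cE_i(\xi)} .
\]
The function $\cE_i$ has Lipschitz constant $O(|A_{n_i}|)$. So it varies by at most $1/k$ on intervals of length $e^{\gamma n_i-2\sigma m}$. Let $R=e^{\gamma(n+m_k)}$. Cover $[-R,R]$ by such intervals and use \eqref{eq:local} on each of them. This gives
\[
\int_{-R}^R|\F\bar\nu|^2e^{-k\cE_i}\,d\xi\le Ce^{3\sigma m-\gamma n_i}\int_{-2R}^{2R}e^{-k\cE_i}\,d\xi\le Ce^{4\sigma m}Z^{(i)},
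\]
where $Z^{(i)}$ is $Z_{m_i}(k)$ computed from the blocks starting at $n_i$. In the last step we took $\xi A_{n_i}$ as the new variable. Its range is admissible because $n+m_k-n_i\le(1+\eta/2)m_i$, so that $2R|A_{n_i}|\le e^{(1+\eta)\gamma m_i}$.

Since $r_1R=e^{\gamma m_k/3}$, the frequencies beyond $R$ contribute $o(1)$ to $\|\bar\rho*g_{r_1}\|_2^2$. By Jensen's inequality,
\[
-\dH(\bar\rho*g_{r_1})\le\log\|\bar\rho*g_{r_1}\|_2^2\le4\sigma m+\sum_{i<k}\log(1+Z^{(i)})+O(1).
\]
On the other hand, $\dH(\bar\rho*g_{r_2})\le O(1)$. So \eqref{eq:debruijn} and Proposition \ref{pr:main} give, for large $m$,
\[
\int_{r_1}^{r_2}\E\big[\mathbf 1_{\rm good}\,\|r(\bar\rho*g_r)'\|_1^2\big]\frac{dr}r\le Cm\exp(-c_0k^{3/2}).
\]
We have $\log(r_2/r_1)=\gamma\theta^km/3$. Choose $r$ at which the expectation is at most its average, and apply the Cauchy--Schwarz inequality. Replacing $\bar\rho$ by $\rho_\omega$ and restoring the bad $\omega$ costs $O(\sigma)+o(1)$, because $\|rg_r'\|_1\le1$.
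\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
We multiply the gains from successive pieces of the series, as in \cite{V,Ki}. Let $\psi$ be an even Schwartz function such that $\F\psi$ is supported in $\{1/2\le|\xi|\le2\}$ and $\sum_{j\in\Z}\F\psi(2^{-j}\xi)=1$ for $\xi\ne0$. Put
\[
\psi_s(x)=s^{-1}\psi(x/s),\qquad D(s)=\|\mu*\psi_s\|_1,\qquad D^*(m)=\sup\{D(s):s\le e^{-2\gamma m}\}.
\]
The function $D$ is bounded. Take $r$ from Lemma \ref{lm:smooth}, and note that $r\ge e^{-2\gamma m}$.

Suppose first that $e^{-\Lambda}r\le s\le r$. Since $\F g_1'$ vanishes only at the origin, we can write $\psi_s=\psi_s*(rg_r')*\Phi$ with $\|\Phi\|_1\le C$. The measure $\mu$ is the average over $\omega$ of the convolution of $\rho_\omega$ with the image of $\mu$ under $x\mapsto A_nx$. Hence
\[
D(s)\le C\,\E\big[\|r(\rho_\omega*g_r)'\|_1\cdot D(s/|A_n|)\big].
\]
By Hoeffding's inequality, $s/|A_n|\le e^{-\gamma m_k/4}$ outside an event of probability $O(e^{-cm})$, where $c>0$ depends on $k$. Therefore
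\begin{equation}\label{eq:rec}
D(s)\le C\kappa_kD^*(\theta^km/8)+O(e^{-cm}).
\end{equation}

For smaller $s$, let $\tau$ be the first time with $s/|A_\tau|\ge e^{-\Lambda}r$. This is a bounded stopping time, and $s/|A_\tau|\le r$. Self-similarity gives $D(s)\le\E D(s/|A_\tau|)$. So \eqref{eq:rec} holds for all $s\le r$, and its right side bounds $D^*(m)$.

Let $A>0$. Since $\kappa_k$ decays faster than exponentially, we can fix $k$ with $C\kappa_k\le\frac12(\theta^k/8)^A$. Writing $m'=\theta^km/8$, we get
\[
m^AD^*(m)\le\tfrac12(m')^AD^*(m')+O(1)
\]
for all large powers of two $m$. Thus $m^AD^*(m)$ is bounded. In other words, $D(s)=O((\log1/s)^{-A})$ for every $A$.

The difference between $\mu$ and $\sum_{j\ge1}\mu*\psi_{2^{-j}}$ is a Schwartz function, and we have shown that the series converges absolutely in $L^1$. Hence $\mu$ has a density $f$. By Bernstein's inequality, for small $r>0$,
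\[
\|f(\cdot+r)-f\|_1\le Cr+C\sum_{j\ge1}\min\{1,2^jr\}D(2^{-j})=O\big((\log1/r)^{1-A}\big)
\]
for every $A>1$. This proves Theorem \ref{th:main}.\qed

\subsection{Proof of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:proj}]
In the directions described, the projected system has $h=-\sum p_i\log p_i=s\chi>\chi$, so Theorem \ref{th:main} applies. By the open set condition, distinct words give distinct maps of the plane. Two distinct homotheties have the same projection in at most one direction, and there are countably many pairs of words.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
By Theorem \ref{th:main}, (b) implies (a). Suppose now that $\vartheta=1/\lambda$ is a Pisot or Salem number. We combine the classical slow decay of the Fourier transform for such numbers (see \cite{PSS}) with a Baire category argument as in \cite{SV}.

By Minkowski's theorem there is $\alpha\in\Z[\vartheta]$, $\alpha\ge1$, whose images under all the other embeddings of $\Q(\vartheta)$ have modulus at most $1/2$. Taking traces gives $\|\alpha^k\vartheta^j\|=O(2^{-k})$ uniformly in $j\ge0$. Fix $\delta\in(0,1/4)$ with $(1-2\delta)^{\log\alpha/\log\vartheta}\ge2^{-1/4}$. Consider the map $x\mapsto\lambda x$ with probability $1-\delta$, and the maps $x\mapsto\lambda x+b_i$, $1\le i\le N$, with probability $\delta/N$ each.

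We claim that $\mu$ is singular when all $b_i$ are rational. By scaling, we may take them to be integers. Then
\[
\F\mu(\alpha^k\vartheta^n)=\prod_{j=-\infty}^{n}P(\alpha^k\vartheta^j),
\]
where $P$ is a trigonometric polynomial with $|P(x)|\ge\max\{1-2\delta,\,1-C\|x\|\}$. Let $0\le n\le2^k$. The product of the moduli over $j\ge0$ is bounded below, and so is the product over those $j$ with $\alpha^k\vartheta^j<1$. At most $k\log\alpha/\log\vartheta$ factors remain. Hence $|\F\mu(\alpha^k\vartheta^n)|\ge c2^{-k/4}$, and
\begin{equation}\label{eq:lac}
\sum_{n=0}^{2^k}|\F\mu(\alpha^k\vartheta^n)|^2\to\infty\quad\text{as $k\to\infty$.}
\end{equation}

Kittle and Kogler \cite[Theorem 1.1]{KK3} proved that an absolutely continuous self-similar measure has a density in $L^p$ for some $p>1$. On a bounded interval, a trigonometric sum with frequencies $\xi_0\vartheta^n$, where $\xi_0\ge1$, has $L^{p/(p-1)}$ norm at most a constant times the $\ell^2$ norm of its coefficients. This is the classical inequality for lacunary sums, and the constant does not depend on $\xi_0$. By duality, a density in $L^p$ would contradict \eqref{eq:lac}. Self-similar measures are of pure type, so the claim follows.

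The measure $\mu$ depends continuously on $(b_i)\in\R^N$. It is singular if and only if, for every $n$, some open set of length less than $1/n$ has measure greater than $1-1/n$. So the singular parameters form a $G_\delta$ set, which is dense by the claim. It therefore contains a point whose coordinates are linearly independent over $\Q(\lambda)$.

For this point, take $L$ with $\lambda^L<1/2$. Given the letters at the positions not divisible by $L$, a composition of the maps determines the remaining letters. Hence $h\ge L^{-1}\delta\log N$, which exceeds $\chi$ for large $N$. Thus (a) fails.
\end{proof}

\end{document}
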